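\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Space curves of every genus via residues along a quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem1}[theorem]{Remark}
\newenvironment{remark}{\begin{rem1}\em}{\end{rem1}}

\newcommand{\cnums}{{\mathbb C}}
\newcommand{\znums}{{\mathbb Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\overline{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\pagestyle{plain}

\begin{abstract}
We compute, for all $d$ and $g$, the number of space curves of degree $d$
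and genus $g$ that meet a quadric surface in $2d$ given general points. The
answer is a positive sum over integer flows on bipartite graphs. These numbers
are the Gopakumar-Vafa invariants of an open Calabi-Yau threefold in a blowup
of $\P^{3}$. We prove that their growth obeys the Bekenstein-Hawking formula
for spinning black holes, with the exact constant. The method is to control a
degeneration of the curves by the residue theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q\subset \P^{3}$ be a smooth complex quadric and let $Z\subset Q$ be a
set of $2d$ general points. A \emph{$Z$-curve} is a reduced curve
$C\subset \P^{3}$ of degree $d$ which contains $Z$ and has no component in
$Q$. By B\'ezout's theorem, it meets $Q$ transversally and only along $Z$.
Curves of degree $d$ have $4d$ expected moduli in every genus, and $Z$ imposes
$4d$ conditions. We write $N_{g,d}$ for the number of irreducible $Z$-curves
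of geometric genus $g$.

A \emph{diagram} of degree $d$ consists of signs
$\sigma_{1},\dots ,\sigma_{2d}\in \{\pm 1\}$ and integers $k_{ij}\geq 0$, for
$1\leq i<j\leq 2d$, such that $k_{ij}=0$ when $\sigma_{i}=\sigma_{j}$ and
\begin{equation}\label{eq: flow}
\sum_{j>i}k_{ij}-\sum_{j<i}k_{ji}=\sigma_{i}\qquad \text{for every }i.
\end{equation}
We regard it as a graph on $\{1,\dots ,2d\}$, with an edge $ij$ of weight
$k_{ij}$ whenever $k_{ij}>0$.

\begin{theorem}\label{thm: count}
There are finitely many $Z$-curves. Each is smooth, and its normal bundle
satisfies $H^{0}(\NN_{C}(-2))=H^{1}(\NN_{C}(-2))=0$. For all $d\geq 1$ and
$g\geq 0$,
\[
N_{g,d}=\sum \ \prod_{\text{edges }ij}k_{ij},
\]
where the sum is over the connected diagrams of degree $d$ with $2d-1+g$ edges.
\end{theorem}

For example, the only connected diagram of degree $3$ has signs
$({+}{+}{-}{+}{-}{-})$ and edges $13,23,34,45,46$ of weight one. It
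corresponds to the twisted cubic through six points. The non-zero values with
$d\leq 5$ are
\[
N_{0,1}=1,\quad N_{0,3}=1,\quad N_{0,4}=4,\quad N_{0,5}=105,\quad N_{1,5}=2.
\]
One also finds $N_{2,6}=0$ and $N_{3,6}=1$.

Plane curves of every genus were counted by Caporaso and Harris \cite{CH} and
by Mikhalkin \cite{Mi}. In space, Vakil \cite{Va} treated genus zero and one,
and Brugall\'e and Mikhalkin \cite{BM} introduced floor diagrams for genus
zero; see also \cite{BG,Ko}. For arbitrary genus there are algorithms for
virtual counts, for instance \cite{Par}, but we know of no earlier enumerative
formula covering all degrees and genera. The \emph{existence} of curves with a
general quadric section was studied by Ellingsrud and Hirschowitz \cite{EH},
Perrin \cite{Pe}, and Larson \cite{La}. The vanishing of $N_{1,4}$, $N_{2,5}$
and $N_{2,6}$ agrees with exceptional cases in \cite{La}.

Our starting point is the work of Bryan and Karp \cite{BK}, who studied the
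closed topological vertex inside the blowup of $\P^{3}$ at six points. Blow up
$Z$ and remove the proper transform of $Q$. The result is an open Calabi-Yau
threefold, and the numbers $N_{g,d}$ are Gopakumar-Vafa invariants of it
(Proposition~\ref{prop: GV}). The case $d=3$ recovers the invariants of the
closed vertex in degree $(1,1,1)$.

The formula of Theorem~\ref{thm: count} has no cancellation, which allows us
to determine the growth of these invariants. For $x>0$ write
$x=4\sin^{2}(\lambda /2)$, where $0<\lambda \leq \pi$ if $x\leq 4$, and
$\lambda =\pi +i\tau$ with $\tau$ real if $x\geq 4$. Put
\[
\Phi (x)=\tfrac{2\sqrt{2}}{3}\sqrt{\lambda (2\pi -\lambda )}.
\]

\begin{theorem}\label{thm: growth}
For every $x>0$,
\[
\lim_{d\to \infty }d^{-3/2}\log \sum_{g}N_{g,d}\,x^{g}=\Phi (x).
\]
More precisely, if $d\to \infty$ and $g/d^{3/2}\to \gamma =x\Phi '(x)$, then
\[
d^{-3/2}\log N_{g,d}\longrightarrow \Phi (x)-\gamma \log x.
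\]
\end{theorem}

As $x$ varies, $\gamma$ takes every value in $(0,2\sqrt{2}/3)$. Setting $x=1$,
the total number of irreducible $Z$-curves is
$\exp \big((\tfrac{2\pi \sqrt{10}}{9}+o(1))d^{3/2}\big)$.

Katz, Klemm, and Vafa \cite{KKV} proposed that Gopakumar-Vafa invariants
account for the entropy of the spinning black holes of \cite{BMPV}. Their index,
formed from our invariants, is
\[
\Omega (d,m)=\sum_{g}\binom{2g+2}{g+1+m}N_{g,d},
\]
where $m$ is twice the spin. For a compact Calabi-Yau threefold whose Picard
group is generated by $H$, the predicted entropy is
$\pi \sqrt{8d^{3}/(9H^{3})-m^{2}}$. This has been tested numerically in
\cite{HKMT,AKP}. The classical derivations of black hole entropy
\cite{SV,BMPV} concern $K3$ surfaces and tori and rest on modular invariance.
We obtain the predicted formula, with $H^{3}=1$, by counting actual curves.

\begin{corollary}\label{cor: entropy}
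If $d\to \infty$ and $m/d^{3/2}$ tends to a limit of absolute value less than
$2\sqrt{2}/3$, then
\[
\log \Omega (d,m)\sim \pi \sqrt{\tfrac{8}{9}d^{3}-m^{2}}.
\]
\end{corollary}

\begin{remark}
Our Calabi-Yau threefold is not compact and it depends on $Z$. We do not prove
the entropy formula for a compact Calabi-Yau threefold. Nor do we prove it for
the ordinary Gromov-Witten invariants of $\P^{3}$, which in positive genus also
see curves lying in $Q$, such as the elliptic quartic through eight points.
\end{remark}

The strategy of pulling the points apart by a torus action comes from the
theory of floor diagrams \cite{BM}. The difficulty in higher genus is that a
limit curve might have multiple components, or components in $Q$. We exclude
both with residue identities in the spirit of the Reiss relation
(cf.~\cite{Gr}). The asymptotic analysis adapts the entropy method for integer
flows \cite{Ba,LM}.

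\section{Local invariants of a blowup of $\P^{3}$}\label{sec: local}

In this section we assume Theorem~\ref{thm: count} and translate it into
Gromov-Witten theory.

Let $X$ be the blowup of $\P^{3}$ along $Z=\{p_{1},\dots ,p_{2d}\}$, with
exceptional divisors $E_{i}$, and let $S$ be the proper transform of $Q$.
Since $-K_{X}=2S$, the threefold $Y=X\setminus S$ has trivial canonical bundle.
Let $h$ be the class of a general line, let $e_{i}$ be the class of a line in
$E_{i}$, and put
\[
\beta =dh-e_{1}-\dots -e_{2d}.
\]
We denote by $\M_{g}(Y,\beta )\subset \M_{g}(X,\beta )$ the open substack of
stable maps with image in $Y$.

\begin{proposition}\label{prop: GV}
The stack $\M_{g}(Y,\beta )$ is proper, and the degrees
$\langle \;\rangle^{Y}_{g,\beta }$ of its virtual classes satisfy
\[
\sum_{g}\langle \;\rangle^{Y}_{g,\beta }\,\lambda^{2g-2}
=\sum_{g}N_{g,d}\left(2\sin \tfrac{\lambda }{2}\right)^{2g-2}.
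\]
\end{proposition}

As $\beta$ is primitive, this says that the $N_{g,d}$ are the Gopakumar-Vafa
invariants of $Y$ in the class $\beta$.

\textsc{Proof:} The affine planes $E_{i}\setminus S$ contain no complete
curves. The image cycle of a map in $\M_{g}(Y,\beta )$ is therefore the proper
transform of a connected cycle of degree $d$ in $\P^{3}$ which contains $Z$ and
has no component in $Q$. By B\'ezout's theorem this cycle is reduced, so it is
a connected $Z$-curve $C$. Conversely, the proper transform of such a curve
lies in $Y$ and has class $\beta$. It is smooth, with normal bundle
$\NN_{C}(-Z)=\NN_{C}(-2)$, and so it is infinitesimally rigid.

Thus $\M_{g}(Y,\beta )$ is a finite disjoint union of spaces of degree one maps
to smooth rigid curves. By Pandharipande's theorem \cite{Pa}, the degree one
maps to a smooth, infinitesimally rigid curve of genus $g$ in a Calabi-Yau
threefold contribute $(2\sin (\lambda /2))^{2g-2}$. \qed

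\begin{remark}
Since $\NN_{C}(-Z)$ has no cohomology, each $Z$-curve deforms uniquely when $Z$
moves off $Q$. Hence at least $N_{g,d}$ isolated smooth curves of degree $d$
and genus $g$ pass through $2d$ general points of $\P^{3}$. In genus zero there
are no others. Indeed, an irreducible rational curve of degree $e$ in $Q$
contains at most $2e-1$ points of $Z$, and a curve of degree $e$ not in $Q$
contains at most $2e$. So a genus zero stable map of degree $d$ through $Z$ has
no non-constant component in $Q$.
\end{remark}

\section{Space curves and deformations of a grid}\label{sec: grid}

In this section we degenerate $Z$ and describe all $Z$-curves in terms of
deformations of a union of lines in $\P^{1}\times \P^{1}$.

Choose coordinates with $Q=\{z_{1}z_{4}=z_{2}z_{3}\}$ and put
\[
\varphi =z_{1}/z_{2},\qquad \psi =z_{3}/z_{4},\qquad y=z_{2}/z_{4},\qquad
w=\varphi -\psi .
\]
The map $\pi =(\varphi ,\psi )$ to $\P^{1}\times \P^{1}$ is defined away from
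the lines $z_{1}=z_{2}=0$ and $z_{3}=z_{4}=0$, which lie in $Q$. It identifies
their complement with the complement of the zero section in $\LL =\O (-1,1)$.
There $Q$ is the preimage of the diagonal, and $y$ is the fiber coordinate with
respect to a frame $s_{0}$ of $\LL$ over $\mathbb{A}^{1}\times \mathbb{A}^{1}$.

Let $\Bbbk$ be an algebraic closure of
$\cnums (\xi_{1},\eta_{1},\dots ,\xi_{2d},\eta_{2d})$, and let
$K=\bigcup_{n}\Bbbk ((t^{1/n}))$ be the field of Puiseux series. Let $R$ be its
valuation ring and $\mm$ the maximal ideal, with $\val (t)=1$. Define
$p_{i}\in Q(K)$ by
\[
\varphi =\psi =\xi_{i},\qquad y=y_{i}:=\eta_{i}t^{i},
\]
and let $q_{i}=\pi (p_{i})$. The $\xi_{i}$ and $y_{i}$ are algebraically
independent over $\cnums$, so $Z=(p_{i})$ is a geometric generic point of
$Q^{2d}$. The assertions of Theorem~\ref{thm: count} are constructible
conditions on $Z$. It therefore suffices to prove them for this $Z$, over the
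algebraically closed field $K$.

Any given curve over $K$ is defined over some $\Bbbk ((t^{1/n}))$. When
discussing its model we also write $R$ for the complete discrete valuation ring
$\Bbbk [[t^{1/n}]]$, with $n$ sufficiently divisible.

Given signs $\sigma_{i}$ with sum zero, let $\ell_{i}$ be the line
$\varphi =\xi_{i}$ if $\sigma_{i}=1$, and the line $\psi =\xi_{i}$ if
$\sigma_{i}=-1$. Then
\[
\deg \LL |_{\ell_{i}}=\sigma_{i}.
\]
We call $\Gamma_{\sigma }=\bigcup \ell_{i}$ a \emph{grid}. It has $d^{2}$ nodes,
indexed by the pairs $i<j$ with $\sigma_{i}\neq \sigma_{j}$.

\begin{proposition}\label{prop: grid}
Every $Z$-curve $C$ over $K$ is mapped by $\pi$ birationally onto a curve
$\Gamma$ of bidegree $(d,d)$, whose reduction modulo $\mm$ is a grid.
\end{proposition}

\textsc{Proof:} Since $C\cap Q=Z$, the map $\pi$ is defined along $C$, and
$\Gamma =\pi_{*}C$ is a divisor of bidegree $(d,d)$. Let $G(\varphi ,\psi )$ be
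its equation, scaled to have coefficients in $R$ and non-zero reduction
$\bar G$.

The function $w$ is a local coordinate on $C$ at $p_{i}$. According to
Lemma~\ref{lem: integral}, which is proved in Section~\ref{sec: residues}, the
expansions of $\varphi$ and $y$ at $p_{i}$ satisfy
\begin{equation}\label{eq: integral}
\varphi_{i}(w)\in \xi_{i}+wR[[w]],\qquad y_{i}(w)/y_{i}\in 1+wR[[w]].
\end{equation}
Consider $\bar G(\varphi ,\varphi -w)$ as a polynomial in $\varphi$ over
$\Bbbk [[w]]$. It is non-zero, its degree is at most $2d$, and by
\eqref{eq: integral} it has the $2d$ distinct roots $\bar \varphi_{i}(w)$. Its
coefficient of $\varphi^{2d}$ is thus non-zero. That coefficient is the
coefficient $c\in \Bbbk$ of $\varphi^{d}\psi^{d}$ in $\bar G$. Setting $w=0$
gives
\[
\bar G(\varphi ,\varphi )=c\prod_{i}(\varphi -\xi_{i}).
\]
So the reduction $\bar \Gamma$ meets the diagonal transversally at the points
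$q_{i}$ and nowhere else. As the diagonal is ample, $\bar \Gamma$ is reduced.
Hence $\Gamma$ is reduced and $C\to \Gamma$ is birational.

The model $\{G=0\}$ is smooth over $R$ at the point $q_{i}$ of its special
fiber, with completed local ring $R[[w]]$. By \eqref{eq: integral}, the rational
function $y/t^{i}$ is a unit at this point. So $y$ has valuation $i$ along the
component of $\bar \Gamma$ through $q_{i}$, and different points $q_{i}$ lie on
different components. Every component therefore has intersection number one
with the diagonal, and is a line of one of the two rulings. \qed

\medskip
Fix $\sigma$, and let $G_{\sigma }$ be the product of the equations
$\varphi -\xi_{i}$ or $\psi -\xi_{i}$ of the lines $\ell_{i}$. A curve of
bidegree $(d,d)$ through the $q_{i}$ with reduction $\Gamma_{\sigma }$ has a
unique equation
\[
G_{\sigma }+(\varphi -\psi )P=0,
\]
where $P$ has degree at most $d-1$ in each variable and coefficients in $\mm$.
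Consider this family over the power series ring $A$ in the $d^{2}$ coefficients
of $P$, and complete it along $\Gamma_{\sigma }$.

For each node $ij$, let $U_{ij}$ be the affine open set of the resulting formal
scheme obtained by deleting all the lines except $\ell_{i}$ and $\ell_{j}$. The
usual successive approximation for a node gives functions $u_{ij},v_{ij}$ on
$U_{ij}$ with
\[
u_{ij}v_{ij}=\eps_{ij}\in A.
\]
They reduce to affine coordinates, centered at the node, on $\ell_{i}$ and
$\ell_{j}$ respectively. The linear term of $\eps_{ij}$ is a non-zero multiple
of the value of $P$ at the node, because $\varphi -\psi$ does not vanish there.
By Lagrange interpolation these $d^{2}$ values are coordinates on the space of
polynomials $P$. Therefore
\[
A=\Bbbk [[\eps_{ij}]].
\]

Let $E$ be a set of nodes, and let $A_{E}$ be the quotient of $A$ by the
$\eps_{ij}$ with $ij\notin E$. Over $A_{E}$ the nodes outside $E$ persist.
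Separating their branches gives a projective family $\CC_{E}$ of nodal curves
with sections $q_{i}$. Its special fiber $C_{E}$ is a union of the lines
$\ell_{i}$ with dual graph $E$. A point
$\eps \in (\mm \setminus \{0\})^{E}$ defines by base change a family
$\CC_{\eps }$ over $R$. Its generic fiber is smooth, and is the normalization of
the corresponding curve $\Gamma$.

\begin{lemma}\label{lem: triples}
The $Z$-curves over $K$ correspond bijectively to the triples
$(\sigma ,E,\eps )$ such that, on the generic fiber of $\CC_{\eps }$, the bundle
$\LL$ has a nowhere vanishing section $s$ with $s(q_{i})=y_{i}s_{0}$ for all
$i$.
\end{lemma}

\textsc{Proof:} By Proposition~\ref{prop: grid}, a $Z$-curve determines
$\Gamma$, and hence a triple. The map from its normalization to $\P^{3}$ is a
section $s$ as described. Conversely, $s$ is unique if it exists, since each
component contains some $q_{i}$. Its image is a curve of degree $d$ containing
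$Z$. No component of it lies in $Q$, since $\Gamma$ does not contain the
diagonal. \qed

\section{Computing the numbers $N_{g,d}$}\label{sec: computing}

We now solve for $\eps$. Fix $\sigma$ and $E$. We work on the formal completion
of $\CC_{E}$, or of $\CC_{\eps }$, and write $B$ for the base ring $A_{E}$ or
$R$. A \emph{framed} line bundle is a line bundle with a trivialization along
each section $q_{i}$. We frame $\LL$ by $\eta_{i}s_{0}$.

Let $V_{i}$ be the open set obtained from $\ell_{i}\subset C_{E}$ by deleting
the nodes in $E$. The $V_{i}$, together with the $U_{ij}$ for $ij\in E$, form
an open cover. Given units $a_{ij}$ on $U_{ij}\cap V_{i}$ and $b_{ij}$ on
$U_{ij}\cap V_{j}$, let $[a,b]$ be the line bundle with generators $s_{i}$ on
$V_{i}$ and $s_{ij}$ on $U_{ij}$, related by
\[
s_{i}=a_{ij}s_{ij},\qquad s_{j}=b_{ij}s_{ij}.
\]
We frame it by the $s_{i}(q_{i})$. There is no cocycle condition, because the
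$V_{i}$ are disjoint and two of the $U_{ij}$ can overlap only inside one
$V_{i}$.

\begin{lemma}\label{lem: picard}
Every framed line bundle of degree zero on each $\ell_{i}$ is isomorphic to
$[1,c]$ for a unique $c\in (B^{\times })^{E}$.
\end{lemma}

\textsc{Proof:} On the special fiber, the framing trivializes the bundle on
each $\ell_{i}$, and $c$ records the gluing at the nodes. Across a small
extension of Artin quotients of $B$, the lifts of a framed bundle form a torsor
under $H^{1}(C_{E},\O (-\sum q_{i}))$, and the lifts of $c$ form a torsor under
$\Bbbk^{E}$. The induced map
\[
\Bbbk^{E}\longrightarrow H^{1}\big(C_{E},\O (-\textstyle\sum q_{i})\big)
\]
is, up to sign, the connecting map of the normalization sequence. It is an
isomorphism because $\O_{\ell_{i}}(-q_{i})$ has no cohomology. The lemma follows
by induction and passage to the limit, since framed bundles have no
automorphisms. \qed

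\medskip
Let $k$ be a diagram with signs $\sigma$ and edge set $E$. By \eqref{eq: flow},
the bundle $[u^{k},v^{-k}]$ has degree $\sigma_{i}$ on $\ell_{i}$, as does
$\LL$. Lemma~\ref{lem: picard} gives units $c_{ij}\in A_{E}^{\times }$,
depending on $k$, such that
\begin{equation}\label{eq: L}
\LL \cong [u^{k},\,c\,v^{-k}].
\end{equation}

\begin{proposition}\label{prop: equations}
The section $s$ of Lemma~\ref{lem: triples} exists if and only if, for some
diagram $k$ with signs $\sigma$ and edge set $E$,
\begin{equation}\label{eq: binomial}
\eps_{ij}^{k_{ij}}=t^{j-i}c_{ij}(\eps )\qquad \text{for all }ij\in E.
\end{equation}
\end{proposition}

\textsc{Proof:} Suppose that $s$ exists. Its divisor on the normal surface
$\CC_{\eps }$ is supported on the special fiber. Evaluating at $q_{i}$ shows
that $s_{i}=s/t^{i}$ generates $\LL$ on $V_{i}$ and agrees with the framing. In
particular $s$ is regular on $\CC_{\eps }$.

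The completed local ring at a node $ij$ is $R[[u,v]]/(uv-\eps_{ij})$. The
principal divisors supported on its special fiber are generated by those of $u$
and of a uniformizer of $R$. So $s$ is there a generator of $\LL$ times
$t^{i}u^{k_{ij}}$, for some $k_{ij}\in \znums$. Its valuation along $\ell_{j}$
is
\[
i+k_{ij}\val (\eps_{ij})=j,
\]
so $k_{ij}>0$. The reduction of $s_{i}$ is a rational section of
$\LL |_{\ell_{i}}$ with zeros of order $k_{ij}$ for $j>i$ and poles of order
$k_{ji}$ for $j<i$. This gives \eqref{eq: flow}, so $k$ is a diagram. The
generators $s_{ij}=s/(t^{i}u_{ij}^{k_{ij}})$ on $U_{ij}$ satisfy
\begin{equation}\label{eq: frames}
s_{i}=u_{ij}^{k_{ij}}s_{ij},\qquad
s_{j}=t^{i-j}\eps_{ij}^{k_{ij}}v_{ij}^{-k_{ij}}s_{ij}.
\end{equation}
Comparing with \eqref{eq: L}, the uniqueness in Lemma~\ref{lem: picard} gives
\eqref{eq: binomial}.

Conversely, assume \eqref{eq: binomial}. By \eqref{eq: L}, $\LL$ has local
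generators satisfying \eqref{eq: frames}, with $s_{i}(q_{i})=\eta_{i}s_{0}$.
The sections $t^{i}s_{i}$ and $t^{i}u_{ij}^{k_{ij}}s_{ij}$ glue to a formal
section $s$, which is algebraic by the theorem on formal functions. Its zero
scheme is killed by a power of $t$, since $u_{ij}$ divides $\eps_{ij}\neq 0$.
So $s$ vanishes nowhere on the generic fiber. \qed

\medskip
We can now prove Theorem~\ref{thm: count}.

\emph{The count.} Fix a diagram and choose a $k_{ij}$th root
$\rho_{ij}\in A_{E}^{\times }$ of each $c_{ij}$. Then \eqref{eq: binomial} says
that
\[
\eps_{ij}=\zeta_{ij}\,t^{(j-i)/k_{ij}}\rho_{ij}(\eps ),\qquad
\zeta_{ij}^{k_{ij}}=1.
\]
For each choice of the roots of unity, the right hand side is a contraction of
$\mm^{E}$, so there is exactly one solution. Its coordinates are non-zero, and
it determines the $k_{ij}$ and $\zeta_{ij}$. Each diagram therefore accounts for
exactly $\prod k_{ij}$ curves, and every $Z$-curve comes from exactly one
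diagram. There are finitely many diagrams, since \eqref{eq: flow} forces
$k_{ij}\leq d$. The normalization of the curve is a smoothing of $C_{E}$. So it
is connected precisely when the diagram is, and then its genus is $|E|-2d+1$.

\emph{Smoothness.} The normalization is immersed in $\P^{1}\times \P^{1}$, and
this immersion identifies only the two points over each node $ij\notin E$. At
these points $s$ has the different valuations $i$ and $j$. Hence the map to
$\P^{3}$ is an embedding.

\emph{The normal bundle.} The derivations $\partial /\partial \xi_{i}$ and
$\eta_{i}\partial /\partial \eta_{i}$ extend to $\Bbbk$, and they act on $K$
coefficientwise. Applied to the equations of $C$, they give first order
deformations which move the $p_{i}$ in all directions along $Q$. So
$H^{0}(\NN_{C})\to \NN_{C}|_{Z}$ is surjective, and
$H^{1}(\NN_{C}(-2))\to H^{1}(\NN_{C})$ is injective. We have
$\NN_{C}^{\vee }\otimes K_{C}\cong \NN_{C}(-4)$. By Serre duality,
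multiplication by the equation $F$ of $Q$ is a surjection
\[
H^{0}(\NN_{C}(-4))\longrightarrow H^{0}(\NN_{C}(-2)).
\]
Let $F'$ be a quadratic form vanishing nowhere on $Z$. Then multiplication by
$F'/F$ preserves $H^{0}(\NN_{C}(-2))$, while it lowers the order of vanishing at
each $p_{i}$. Every component of $C$ contains some $p_{i}$, so this space is
zero. Finally $\chi (\NN_{C}(-2))=0$ by Riemann-Roch, and so $H^{1}$ vanishes as
well. \qed

\section{The growth of the numbers $N_{g,d}$}\label{sec: growth}

In this section we prove Theorem~\ref{thm: growth} and
Corollary~\ref{cor: entropy}. Fix $x>0$. Put $\omega (0)=1$ and $\omega (k)=xk$
for $k\geq 1$, and define
\[
f(r)=\log \sum_{k\geq 0}\omega (k)e^{-kr}
=\log \Big(1+\frac{x}{4\sinh^{2}(r/2)}\Big),\qquad r>0.
\]
This function is positive, decreasing and convex. It decays exponentially, and
it equals $-2\log r+O(1)$ near $0$. Let
\[
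I=\int_{0}^{\infty }f\,dr=\int_{0}^{\infty }-rf'\,dr,\qquad
J=\int_{0}^{\infty }(1-e^{-f})\,dr=x\frac{dI}{dx}.
\]
For $x\leq 4$ we have $f(r)=\sum_{n\geq 1}(2-2\cos n\lambda )e^{-nr}/n$, and so
$I=\lambda (2\pi -\lambda )/2$. This extends to all $x>0$ by analyticity. Thus
\begin{equation}\label{eq: Phi}
\Phi (x)=\tfrac{4}{3}\sqrt{I},\qquad
\gamma =x\Phi '(x)=\tfrac{2}{3}J/\sqrt{I}.
\end{equation}
Throughout the section we put
\[
a=\sqrt{I/d},\qquad \mu_{i}=(d+\tfrac12-i)/d.
\]

\begin{proposition}\label{prop: upper}
We have $\sum_{g}N_{g,d}\,x^{g}\leq \exp \big(\Phi (x)d^{3/2}+O(d\log d)\big)$.
\end{proposition}

\textsc{Proof:} Let $W_{\sigma }$ be the sum of $\prod_{i<j}\omega (k_{ij})$
over all diagrams with signs $\sigma$. By Theorem~\ref{thm: count}, the left
hand side is at most $x^{1-2d}\,4^{d}\max_{\sigma }W_{\sigma }$. Equation
\eqref{eq: flow} implies $\sum \sigma_{i}=0$ and
\[
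\sum_{i<j}(j-i)k_{ij}=-\sum_{i}i\sigma_{i}=d\langle \sigma ,\mu \rangle .
\]
We insert this identity and then sum over all $k$, without imposing
\eqref{eq: flow}. This gives
\begin{equation}\label{eq: W}
\log W_{\sigma }\leq ad\langle \sigma ,\mu \rangle
+\sum_{i<j}\frac{1-\sigma_{i}\sigma_{j}}{2}f\big(a(j-i)\big).
\end{equation}

Put $f_{n}=f(an)$ for $n\geq 1$ and $f_{0}=2f_{1}$, and let $T$ be the
$2d\times 2d$ matrix $(f_{|i-j|})$. The sequence $f_{n}$ is convex and tends to
zero, so it is a non-negative combination of the sequences $\max (l-n,0)$,
$l\geq 1$. Each of these yields a Gram matrix of indicator functions of
intervals. Hence $T$ is positive semidefinite, and
\[
\langle \sigma ,T\sigma \rangle \geq 2\langle \sigma ,T\mu \rangle
-\langle \mu ,T\mu \rangle .
\]
The last sum in \eqref{eq: W} is
$\frac14(\langle \mathbf{1},T\mathbf{1}\rangle -\langle \sigma ,T\sigma \rangle )$,
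where $\mathbf{1}=(1,\dots ,1)$. Therefore
\begin{equation}\label{eq: W2}
\log W_{\sigma }\leq \tfrac14\langle \mathbf{1},T\mathbf{1}\rangle
+\tfrac14\langle \mu ,T\mu \rangle
+\langle \sigma ,\,ad\,\mu -\tfrac12T\mu \rangle .
\end{equation}

Let $\nu$ be $\mathbf{1}$ or $\mu$, extended to an affine function on $\znums$.
By symmetry,
\[
\sum_{j\in \znums }f_{|i-j|}\nu_{j}=\nu_{i}\sum_{n\in \znums }f_{|n|}
=\big(2I/a+O(\log d)\big)\nu_{i},
\]
and $I/a=ad$. The terms with $j\notin [1,2d]$, summed in absolute value over
$i\in [1,2d]$, contribute at most $2\sum_{n\geq 1}nf_{n}(1+n/d)=O(d)$. So
$\|T\nu -2ad\,\nu \|_{1}=O(d\log d)$. Since $\sum \mu_{i}^{2}\leq 2d/3$, the
bound \eqref{eq: W2} becomes
\[
\log W_{\sigma }\leq \frac{ad}{2}\Big(2d+\frac{2d}{3}\Big)+O(d\log d)
=\tfrac43\sqrt{I}\,d^{3/2}+O(d\log d),
\]
as required. \qed

\begin{proposition}\label{prop: lower}
If $d\to \infty$ and $g/d^{3/2}\to \gamma$, then
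\[
\liminf d^{-3/2}\log N_{g,d}\geq \Phi (x)-\gamma \log x.
\]
\end{proposition}

\textsc{Proof:} We choose most of the edges at random and then complete them to
a connected diagram.

\emph{Parameters.} Let $\delta >0$ be so small that $-f'>1$ on $(0,\delta ]$ and
\[
\int_{1/\delta }^{\infty }(1-e^{-f})\,dr<\int_{0}^{\delta }e^{-f}\,dr.
\]
This holds for all small $\delta$, since $e^{-f}\sim r^{2}/x$ near $0$. For
$\theta >0$ put
\[
J_{\delta }=\int_{\delta }^{1/\delta }(1-e^{-f})\,dr,\qquad
\kappa_{\theta }=\int_{\theta -1}^{1-\theta }\frac{1-\mu^{2}}{2}\,d\mu .
\]
Then $J_{\delta }<J<J_{\delta }+\delta$, and $\kappa_{\theta }$ increases to
$2/3$ as $\theta \to 0$. We take $\theta$ so small that
\begin{equation}\label{eq: room}
\kappa_{\theta }J_{\delta }<\tfrac23J<\kappa_{\theta }(J_{\delta }+\delta ).
\end{equation}
Constants below may depend on $x,\delta ,\theta$, and $d$ is large.

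\emph{Signs.} Let $b=\lfloor \theta d\rfloor$ and $M=\{b+1,\dots ,2d-b\}$. Give
the first $b$ vertices the sign $+$ and the last $b$ the sign $-$. Let the first
two signs in $M$ be $(-,+)$, and likewise the last two. Choose the remaining
signs successively, keeping the partial sums of $\sigma_{i}-\mu_{i}$ over these
vertices in $[-1,1]$. Then $\sum \sigma_{i}=0$, by symmetry and parity. Runs of
equal signs in $M$ have bounded length, because $|\mu_{i}|\leq 1-\theta /2$
there.

The \emph{flux} at $l$ of a set of weighted edges is the total weight of the
edges $ij$ with $i\leq l<j$. Equation \eqref{eq: flow} says that the flux at
every $l$ equals $h_{l}=\sum_{i\leq l}\sigma_{i}$. For $l\in M$ we have
\begin{equation}\label{eq: capacity}
h_{l}\geq \sum_{i\leq l}\mu_{i}-O(1)=\frac{1-\mu_{l}^{2}}{2}\,d-O(1).
\end{equation}

A \emph{pair} will mean $i<j$ in $M$ with $\sigma_{i}\neq \sigma_{j}$, and we
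put $r_{ij}=a(j-i)$. Let $\chi \geq 0$ be a function of bounded variation
supported in $[0,1/\delta ]$. Then, uniformly in $l\in M$,
\begin{align}
\sum_{\text{pairs}}\chi (r_{ij})
&=\frac{\kappa_{\theta }\,d^{3/2}}{\sqrt{I}}\int \chi \,dr+O(d),
\label{eq: total}\\
\sum_{\substack{\text{pairs}\\ i\leq l<j}}\chi (r_{ij})
&\leq \frac{1-\mu_{l}^{2}}{2}\,\frac{d}{I}\int r\chi \,dr+O(\sqrt{d}).
\label{eq: cut}
\end{align}
To see this, detect pairs by the factor $(1-\sigma_{i}\sigma_{j})/2$. Summation
by parts in $j$, and then in $i$, replaces this factor by
$(1-\mu_{i}\mu_{j})/2$, with an error $O(1)$ for each relevant value of the
other index. What remains are Riemann sums.

\emph{Random edges.} Call a pair \emph{short} if $r_{ij}<\delta$, and
\emph{long} if $\delta \leq r_{ij}\leq 1/\delta$. Give the long pairs
independent random weights, with
\[
\operatorname{Prob}(k_{ij}=k)=\omega (k)\,e^{-kr_{ij}-f(r_{ij})}.
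\]
The mean of $k_{ij}$ is $-f'(r_{ij})$, and it is non-zero with probability
$1-e^{-f(r_{ij})}$.

Apply \eqref{eq: cut} with $\chi =1$ on $[0,\delta )$ and $\chi =-f'$ on
$[\delta ,1/\delta ]$. Our choice of $\delta$ gives $\int r\chi \,dr<I$. By
\eqref{eq: capacity} there is a constant $c>0$ with the following property. Even
if every short pair is given weight one, the mean flux at each $l\in M$ is at
most $h_{l}-2cd$.

The $k_{ij}$ have uniformly bounded exponential moments. Chernoff's inequality
and a union bound show that, with probability at least $1/2$, all of the
following hold:
\begin{enumerate}
\item[(a)] the flux at each $l\in M$ exceeds its mean by at most $cd$;
\item[(b)] the edges at each vertex have total weight at most $d^{2/3}$;
\item[(c)] the number $L$ of edges, and the sum
$\Sigma =\sum (k_{ij}r_{ij}+f(r_{ij}))$ over long pairs, are within $d^{5/4}$ of
their means.
\end{enumerate}
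Call such an outcome \emph{good}. By \eqref{eq: total}, a good outcome has
\begin{align*}
L&=\Big(\frac{\kappa_{\theta }J_{\delta }}{\sqrt{I}}+o(1)\Big)d^{3/2},\\
\Sigma &=\Big(\frac{\kappa_{\theta }}{\sqrt{I}}
\int_{\delta }^{1/\delta }(f-rf')\,dr+o(1)\Big)d^{3/2}.
\end{align*}

\emph{Completion.} Let $v_{1}<\dots <v_{n}$ be the first elements of the runs of
equal signs in $M$. The first and last runs are the single vertices $v_{1}=b+1$
and $v_{n}=2d-b$. The \emph{scaffold} consists of the following edges:
\begin{itemize}
\item an edge from each of the first $b$ vertices to $v_{1}$, and from $v_{n}$
to each of the last $b$ vertices;
\item edges from $v_{s-1}$ to $v$ and from $v$ to $v_{s+1}$, whenever
$v_{s}<v<v_{s+1}$;
\item the path $v_{1},v_{2},\dots ,v_{n}$.
\end{itemize}
These $O(d)$ edges join opposite signs and connect all the vertices. None of
them is a long pair.

Start from a good outcome. By \eqref{eq: total} there are
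$(\kappa_{\theta }\delta /\sqrt{I}+o(1))d^{3/2}$ short pairs. By \eqref{eq: Phi}
and \eqref{eq: room}, we can add short pairs outside the scaffold, each with
weight one, so that the number of edges including the scaffold is exactly
$2d-1+g$.

It remains to give the scaffold positive weights. The edges of the first kind
get weight one. At each $v\in M$ off the path, choose positive weights of size
$O(d^{2/3})$ on its two scaffold edges so that \eqref{eq: flow} holds at $v$.
This is possible by (b). Now \eqref{eq: flow} holds off the path. So the
difference between $h_{l}$ and the current flux at $l$ is zero for $l<v_{1}$ and
for $l\geq v_{n}$, and it is constant for $v_{s}\leq l<v_{s+1}$. A bounded number
of edges of the second kind contribute to each flux. By (a), the constant is
therefore at least $cd-O(d^{2/3})>0$. We take it as the weight of the edge
$v_{s}v_{s+1}$.

We have built a connected diagram with $2d-1+g$ edges, and its restriction to
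the long pairs is the given outcome. The product of the weights of its long
edges equals $e^{\Sigma }x^{-L}$ times the probability of that outcome. Hence
\[
N_{g,d}\geq \tfrac12\min_{\text{good}}e^{\Sigma }x^{-L}.
\]
Let $d\to \infty$, then $\theta \to 0$, and then $\delta \to 0$. By
\eqref{eq: Phi}, $d^{-3/2}\Sigma$ tends to $\Phi (x)$ and $d^{-3/2}L$ tends to
$\gamma$. \qed

\medskip
Propositions~\ref{prop: upper} and~\ref{prop: lower} together prove
Theorem~\ref{thm: growth}.

To prove Corollary~\ref{cor: entropy}, let $m_{0}$ be the limit of $m/d^{3/2}$.
For $x=4\cosh^{2}(\tau /2)$ we have
$\Phi =\frac{2\sqrt2}{3}\sqrt{\pi^{2}+\tau^{2}}$, and we choose $\tau$ so that
$d\Phi /d\tau =m_{0}$. By the chain rule, $m_{0}=\gamma \tanh (\tau /2)$. The
binomial theorem gives
\[
\binom{2g+2}{g+1+m}\leq x^{g+1}e^{-\tau m}.
\]
By Stirling's formula this is an equality up to a factor $e^{o(g)}$ when
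$m/g\to \tanh (\tau /2)$, and in particular when $g/d^{3/2}\to \gamma$. The two
parts of Theorem~\ref{thm: growth} now give matching upper and lower bounds:
\[
d^{-3/2}\log \Omega (d,m)\longrightarrow \Phi (x)-\tau m_{0}
=\pi \sqrt{\tfrac89-m_{0}^{2}}.
\]
This proves the corollary. \qed

\section{Residues along the quadric}\label{sec: residues}

It remains to prove the estimate used in Proposition~\ref{prop: grid}. We return
to the notation of Section~\ref{sec: grid}.

\begin{lemma}\label{lem: integral}
Let $C$ be a $Z$-curve over $K$. Write its branch at $p_{i}$ as
\[
\varphi =\xi_{i}+\sum_{n\geq 1}a_{in}w^{n},\qquad
y=y_{i}\exp \Big(\sum_{n\geq 1}b_{in}w^{n}\Big).
\]
Then all the $a_{in}$ and $b_{in}$ lie in $R$.
\end{lemma}

\textsc{Proof:} Consider the rational $2$-forms
\[
\alpha_{n}=w^{-n}\,d\varphi \wedge \frac{dy}{y},\qquad n\geq 1.
\]
The charts $z_{4}=1$ and $z_{2}=1$ cover $\P^{3}\setminus Q$. In these charts
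$\alpha_{n}$ is respectively
\[
\frac{z_{2}^{n-2}\,dz_{1}\wedge dz_{2}}{(z_{1}-z_{2}z_{3})^{n}}
\qquad \text{and}\qquad
-\frac{z_{4}^{n-1}\,dz_{1}\wedge dz_{4}}{(z_{1}z_{4}-z_{3})^{n}}.
\]
So $\alpha_{n}$ is regular off $Q$ for $n\geq 2$. The form $\alpha_{1}$ has one
further pole, along $z_{2}=0$. Near a point of that plane outside $Q$ we have
$z_{1}\neq 0$, and $\alpha_{1}$ differs from
$\frac{dz_{1}}{z_{1}}\wedge \frac{dz_{2}}{z_{2}}$ by a regular form.

Let $D$ be one of the derivations $\partial /\partial \xi_{j}$ and
$\eta_{j}\partial /\partial \eta_{j}$ of $K$. As $D$ acts coefficientwise, it
does not decrease valuations. Thus
\begin{equation}\label{eq: D}
D(R)\subset R,\qquad Dc/c\in R\quad \text{for all }c\in K^{\times }.
\end{equation}
Extend $D$ to the function field of each component of $C$. Contracting
$\alpha_{n}$ with $D$ gives a rational $1$-form on the normalization of $C$:
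\[
\alpha_{n}(D)=w^{-n}\Big(D\varphi \,\frac{dy}{y}-\frac{Dy}{y}\,d\varphi \Big).
\]
This form does not depend on the extension, since two extensions differ by a
vector field tangent to $C$. Near any point we may therefore use the extension
which kills a local coordinate. That extension acts coefficientwise on Laurent
series, and so it preserves regular functions.

It follows that $\alpha_{n}(D)$ is regular away from $Z$ for $n\geq 2$. For
$n=1$ there may also be poles at the points $p$ where $z_{2}=0$. The residue at
such a point is
\[
\operatorname{ord}_{p}(z_{2})\cdot \frac{D(z_{1}(p))}{z_{1}(p)},
\]
which lies in $R$ by \eqref{eq: D}. By the residue theorem, for every $n\geq 1$
the sum of the residues of $\alpha_{n}(D)$ along $Z$ lies in $R$. Computing
these residues with $Dw=0$, we obtain
\[
n\sum_{i}\Big(b_{in}\,D\xi_{i}-a_{in}\frac{Dy_{i}}{y_{i}}\Big)
+\sum_{i}\sum_{s=1}^{n-1}s\big(b_{is}\,Da_{i,n-s}-a_{is}\,Db_{i,n-s}\big)\in R.
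\]

We conclude by induction on $n$. The double sum is empty for $n=1$, and in
general it lies in $R$ by \eqref{eq: D} and the inductive hypothesis. Taking
$D=\partial /\partial \xi_{j}$ gives $b_{jn}\in R$. Taking
$D=\eta_{j}\partial /\partial \eta_{j}$ gives $a_{jn}\in R$. \qed

\end{document}
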